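\documentclass[12pt, oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Sym}{Sym}

\title{On the Torsion in the Cohomology of Complex Projective Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the torsion in the integral cohomology of a smooth projective complex variety, in all degrees, has order $\exp(O(V\log V))$, where $V$ is the volume of an adjoint polarization. This is optimal up to the logarithm. The proof combines a global form of Lech's inequality with an induction on the dimension. It also gives the bound $\exp(O(d^r\log d))$ for an arbitrary algebraic subset of $\PP^r$ defined in degree $d$.
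\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper bounds the torsion in the integral cohomology of a complex projective variety in every degree. Its starting point is the bound of Gu \cite{Gu} for $\NS(X)_{\tor}=H^2(X,\Z)_{\tor}$.

For an ample line bundle $L$ on a smooth projective variety $X$ of dimension $n$, consider the positive integer
\[
V=V(X,L):=\bigl(K_X+(n+2)L\bigr)^n .
\]

\begin{thm}\label{thm:main}
For every $n\geq1$ there is a constant $C(n)$ such that every smooth projective connected complex variety $X$ of dimension $n$, with an ample line bundle $L$, satisfies
\[
\#H^*(X,\Z)_{\tor}\leq(2V)^{C(n)V}.
\]
\end{thm}

In degree three this bounds the Brauer group modulo its maximal divisible subgroup. The order of growth is correct up to the logarithm, in every degree in which torsion can occur.

\begin{cor}\label{cor:canonical}
If $K_X$ is ample, then
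\[
\log\#H^*(X,\Z)_{\tor}\leq C(n)\,K_X^n\log(2K_X^n).
\]
For each $n\geq2$ there are such varieties, with $K_X^n$ arbitrarily large, for which $\log\#H^k(X,\Z)_{\tor}\geq c(n)K_X^n>0$ for all $2\leq k\leq2n-1$.
\end{cor}

The method also applies to singular varieties and to the hard Lefschetz map.

\begin{thm}\label{thm:sets}
Let $Z\subset\PP^r_\C$ be the common zero set of homogeneous polynomials of degree at most $d$. Then
\[
\#H^*(Z,\Z)_{\tor}\leq(2d)^{C(r)d^r}.
\]
\end{thm}

\begin{thm}\label{thm:HL}
In the setting of Theorem~\ref{thm:main}, assume that $L$ is very ample. For $1\leq j\leq n$, the cokernel of $c_1(L)^j:H^{n-j}(X,\Z)\to H^{n+j}(X,\Z)$ has order at most $(2V)^{C(n)V}$.
\end{thm}

\subsection{Comparison with previous results}
In degree two, Kweon \cite{Kweon} gave an explicit bound in terms of defining equations. Using the method of \cite{GG}, Gu improved it as follows.

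\begin{thm}[Gu]
Let $L$ be very ample, and let $q\geq1$ be the sectional genus of $(X,L)$. Then $\#\NS(X)_{\tor}\leq(768q^5(q+2))^q$.
\end{thm}

The proof uses the Jacobians of a pencil of curves, and so concerns degree two. For a fixed pluricanonical embedding, $q$ and $V$ are proportional, and Theorem~\ref{thm:main} gives a bound of the same shape in all degrees. It does not contain Gu's theorem: our constants come from compactness arguments and are not explicit, and in general $V$ can be much larger than $q$.

In arbitrary degree, the best earlier bound known to us is due to Kweon and Venkatesh \cite{KV}. In the setting of Theorem~\ref{thm:sets} it reads
\[
\#H^k(Z,\Z)_{\tor}\leq2^{d^{2^{3r^2}}}.
\]
They expected a bound doubly exponential in $r$, by analogy with Milnor's bound for Betti numbers \cite{Milnor}. For fixed $r$, Theorem~\ref{thm:sets} lowers the exponent of $d$ from $2^{3r^2}$ to $r+o(1)$. The exponent $r$ is also the optimal one for Betti numbers \cite{WZ}.

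Corollary~\ref{cor:canonical} is an algebraic counterpart of the theorem of Bader, Gelander and Sauer \cite{BGS}, which bounds the logarithm of the torsion linearly by the volume for negatively curved manifolds of dimension other than three. We do not know whether our logarithmic factor can be removed.

\subsection{Strategy of proof}
We factor a bounded multiple of the identity of the chain complex of $X$, up to homotopy, through a complex of rank $O(V)$ with entries bounded by a power of $V$. Hadamard's inequality then bounds the torsion. Such small models are in the spirit of the rebuildings of \cite{ABFG}. There are three steps.

\subsubsection{Charts of bounded volume}
A Frobenius argument shows that adjoint embeddings are Chow semistable up to a bounded factor. This is a global analogue of Lech's inequality \cite{Lech}, whose relation to stability was found by Mumford \cite{Mumford}. A variant of the balanced embeddings of \cite{Zhang} then covers $X$ by $O(V)$ submanifolds of the unit ball, each of bounded volume.

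\subsubsection{Magnification along divisors}
These submanifolds can be arbitrarily close to singular ones. We construct boundedly many smooth divisors $D_i$ near which all the curvature lies. We then embed each $D_i$ so that $X$ looks the same, at all scales, from nearby points of $D_i$.

\subsubsection{Induction on the dimension}
Up to transfers, the strongly curved parts of $X$ are controlled by coverings of subsets of $D_i\times S^1$. These have small models by induction, and the models can be glued.

\subsection{Disclosure of AI use}
This paper, including its proofs, was produced by an AI system.

\section{Notations and preliminaries}

A pair $(X,A)$ is \emph{admissible} if $X$ is smooth, projective and connected of dimension $n$, and both $A$ and $A-K_X$ are very ample. For $n=0$ we allow any finite set, with $A^0=\#X$. Fix a real number $v\geq\max(2,A^n)$.

The letters $c,C$ denote positive constants that depend only on $n$ and on the parameters fixed in the statement at hand. The word \emph{bounded} and the symbols $O(1)$, $\asymp$ refer to such constants. We write $O_X(1)$ when dependence on $X$ and on fixed data on $X$ is allowed. For a morphism $\Phi:X\to\PP^N$, we write $d_\Phi$ for the pullback of the Fubini--Study distance (the angle between lines). Constants never depend on $N$.

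\subsection{Deligne pairings}
Metrics on line bundles are written additively as weights, and $dd^c\log|z|^2=\delta_0$. The Deligne pairing $\langle\varphi_0,\dots,\varphi_n\rangle$ of smooth weights is a real number defined up to a fixed additive constant. It is symmetric and multilinear, and adding a function $u$ to $\varphi_0$ adds $\int u\,dd^c\varphi_1\wedge\dots\wedge dd^c\varphi_n$.

Let $\Phi$ be a vector of sections of an ample line bundle without common zero, and put $\varphi=\log|\Phi|^2$. Its Chow form $\Res_\Phi$ is the resultant of $n+1$ linear combinations of these sections. We have
\begin{equation}\label{eq:chow}
\log\|\Res_\Phi\|^2=\langle\varphi,\dots,\varphi\rangle+O_X(1),
\end{equation}
where the error depends only on $X$, the bundle and the number of sections \cite[\S1]{Zhang}.

\subsection{Analytic sets}\label{sec:analytic}
We use the following standard facts; see \cite{Chirka}. Let $S$ be an analytic subset of pure dimension $d$ of the unit ball of $\C^m$. The ratio $t^{-2d}\operatorname{vol}(S\cap B(x,t))$ increases with $t$. For $x\in S$ and $h$ holomorphic,
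\begin{equation}\label{eq:lelong}
|h(x)|^2\leq C(d)\,t^{-2d}\int_{S\cap B(x,t)}|h|^2 .
\end{equation}

For fixed $m$, cycles of bounded volume form a compact family (Bishop). Hence, if $S$ has bounded volume, there are a radius $\rho\geq c$, a linear map $\pi:\C^m\to\C^d$ of norm at most one, and a ball $\Delta$ about $0$ of radius at least $c$, such that
\[
\pi:S\cap B(0,\rho)\cap\pi^{-1}\Delta\longrightarrow\Delta
\]
is proper of bounded degree. Conversely, a branched cover of bounded degree of $\Delta$ with bounded fibers has bounded volume over $\frac12\Delta$. Finally, a limit of dilations of such sets, with ratios tending to infinity, has volume growth $O(t^{2d})$. It is therefore algebraic of bounded degree (Stoll).

\subsection{Tame maps and their size}
A semialgebraic subset of $\R^l$ is \emph{tame} if $l$ is bounded and the set is defined by at most $v^C$ polynomials of degree at most $v^C$. The coefficients are arbitrary real numbers. A map is tame if it is continuous with tame graph. The exponents implicit in a conclusion may depend on those in the hypotheses.

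In bounded dimension, quantifier elimination, cylindrical decomposition and triangulation have polynomial complexity \cite[Chapters 5 and 11]{BPR}. So tameness is preserved by first-order definitions in boundedly many variables and by taking unions of connected components. In particular, tame homotopies lift tamely to tame coverings. We regard $X$ as a tame set through an embedding by $2n+2$ sections of $A$. Subvarieties of degree $O(v)$ in projective spaces of bounded dimension are tame, and so are morphisms with such graphs.

A complex of based free $\Z$-modules is \emph{tame} if its rank and the absolute values of its matrix entries are at most $v^C$. Tame chain maps and chain homotopies are defined in the same way. A compact tame set $U$ has a cell structure with at most $v^C$ cells, parametrized tamely by convex polytopes. Its cellular complex $C_*(U)$ is tame.

The usual proof of cellular approximation treats one skeleton at a time, by radial projections and homotopy extensions. It has boundedly many steps and so preserves tameness. The degrees of a tame cellular map are at most $v^C$, since they count points of finite tame sets. Thus a tame map induces a tame chain map, functorially up to tame homotopy.

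\begin{defn}
A tame chain map $g$ has \emph{size at most $N$} if, for some bounded integer $M\geq1$, the map $Mg$ is tamely homotopic to a composite of tame chain maps through a tame complex of total rank at most $N$. The size of a tame map of compact sets is the size of the induced chain map.
\end{defn}

Composition with tame maps does not increase the size. Taking the product with a sphere at most doubles it.

By a \emph{branched cover} we mean a finite surjective tame map $E\to U$ of compact sets, with positive multiplicities on $E$, whose fibers form a continuous family of zero-cycles.

\begin{lemma}\label{lem:transfer}
Let $\pi:E\to U$ be a branched cover of bounded degree, and let $g:U\to W$ be tame. If $g\pi$ has size at most $N$, then so does $g$.
\end{lemma}

\begin{proof}
Triangulate $U$ so that $\pi$ is a trivial covering over each open simplex. Each sheet extends to the closed simplex, because its limit sets are finite and connected. These lifts form a cell structure on $E$. Sending a simplex to the sum of its lifts, with multiplicities, is a tame chain map. Its composite with $\pi_*$ is multiplication by the degree, which is locally constant. Rescaling on each component of $U$ makes this composite a fixed bounded integer.
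\end{proof}

\begin{lemma}[Gluing]\label{lem:glue}
Let $O\subset W$ be compact tame sets with $\dim W\leq d$. Let $\tau$ be a continuous map from $W$ to a metric space, such that the preimages $U(z,t)$ of closed balls are tame. Let $t_0,\dots,t_{d+1}>0$ satisfy $t_{j+1}\geq4t_j$. Let $\cN\subset\tau(O)$ be a $t_0$-dense set of at most $v^C$ points, each within distance $2t_{d+1}$ of boundedly many others. Suppose that
\[
U(z,t_j)\longrightarrow U(z,t_{j+1}/2)
\]
has size at most $N_z$ for all $z\in\cN$ and $0\leq j\leq d$. Then the inclusion $O\to\bigcup_zU(z,t_{d+1})$ has size at most $C\sum_zN_z$.
\end{lemma}

\begin{proof}
First consider tame chain maps $B_1\to B_2\to B_3$ that preserve based subcomplexes $A_i\subset B_i$. Suppose that $B_1/A_1\to B_2/A_2$ has size at most $N$, through a complex $Q$, and that $A_2\to A_3$ has size at most $N'$, through $Q'$. We claim that $B_1\to B_3$ has size at most $N+N'$.

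Use the bases to lift the first homotopy to $B_1\to B_2$. A bounded multiple of this map is then homotopic to one that factors through $B'=B_2\times_{B_2/A_2}Q$, an extension of $Q$ by $A_2$. Extend the second homotopy from $A_2$ to $B'$. A bounded multiple of $B'\to B_3$ is then homotopic to one that factors through the pushout of $B'$ along $A_2\to Q'$. This pushout is an extension of $Q$ by $Q'$. All the matrices involved are sums of products of boundedly many tame matrices, which proves the claim.

Now triangulate $W$ compatibly with $O$ and all the sets $U(z,t_j)$. For $\sigma\subset\cN$ put $U_\sigma^j=\bigcap_{z\in\sigma}U(z,t_j)$. Let $B_j$ be the Mayer--Vietoris total complex
\[
B_j=\bigoplus_{p=0}^{d}\ \bigoplus_{\#\sigma=p+1}C_{*-p}(U^j_\sigma).
\]
If $U_\sigma^j\neq\varnothing$ and $z\in\sigma$, then
\[
U_\sigma^j\subset U(z,t_j)\subset U(z,t_{j+1}/2)\subset U_\sigma^{j+1}.
\]
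So $B_j\to B_{j+1}$ has size at most $C\sum N_z$ on each of the $d+1$ graded pieces of the filtration by $p$. By the claim and induction, $B_0\to B_{d+1}$ has size at most $C\sum N_z$.

Finally, choose for each simplex of $O$ a set $U(z,t_0)$ containing it. The usual acyclic carrier construction lifts the inclusion of $O$ to a chain map $C_*(O)\to B_0$ with bounded entries. Compose it with $B_0\to B_{d+1}$ and the augmentation.
\end{proof}

\section{A global Lech inequality}

Let $(X,A)$ be admissible with $n\geq1$. Put $b=(n+1)(n+2)+1$ and
\[
H=H^0(X,(n+1)A),\qquad H'=H^0(X,(b-n-1)A).
\]
The use of the different in the next proof is borrowed from the construction of test elements by Hochster and Huneke \cite[\S6]{HH}.

\begin{lemma}\label{lem:frobenius}
Let $(s_i)$ be a basis of $H$. For infinitely many $q$ there is a subspace $U_q\subset\Sym^qH'$ with $\dim U_q\leq Cq^n$ and
\[
H^0(X,qbA)=\sum_is_i^q\,U_q .
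\]
\end{lemma}

\begin{proof}
For $0\leq l\leq n$ choose general sections $x_{l0},\dots,x_{ln}$ of $A$. They define a finite map to $\PP^n$. Let $\delta_l\in H^0(X,(n+2)A)$ be the product of their Wronskian with a general section of $A-K_X$. The $\delta_l$ have no common zero. Let $S_l$ be the polynomial ring in $x_{l0},\dots,x_{ln}$. Let $U_q$ be a lift to $\Sym^qH'$ of $\sum_l(S_l)_{q(b-n-1)}$.

It suffices to prove the equality after a general specialization to an algebraically closed field of characteristic $p$, for all large powers $q$ of $p$. By Kodaira vanishing and semicontinuity, we may assume that $H^i(X,jA)=0$ for $i>0$ and $1\leq j\leq b$.

The ring $R=\bigoplus_jH^0(X,jA)$ is normal, and it is finite and generically \'etale over $S=S_l$. Let $R^\vee$ be its dual for the trace form. Since $\delta_l$ vanishes on the ramification divisor, $\delta_lR^\vee\subset R$. The ring $R'=R\otimes_SS^{1/q}$ is a subring of $R^{1/q}$ with the same fraction field. Traces of integral elements are integral, so $R^{1/q}$ lies in the trace dual $R^\vee\otimes_SS^{1/q}$ of $R'$. Hence $\delta_lR^{1/q}\subset R'$. Taking $q$-th powers,
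\[
\delta_l^qR\subset\sum_{0\leq\alpha_0,\dots,\alpha_n<q}R^q\,x_{l0}^{\alpha_0}\cdots x_{ln}^{\alpha_n},
\]
where $R^q$ is the subring of $q$-th powers.

The Koszul complex of $\delta_0^q,\dots,\delta_n^q$ and Serre vanishing give $R_{qb}\subset\sum_l\delta_l^qR$ for large $q$. Comparing degrees, we obtain
\[
R_{qb}=\sum_l\sum_{j=0}^n(R_{b-j})^q\,(S_l)_{jq}.
\]
The Koszul complex of $x_{l0},\dots,x_{ln}$ gives $R_{b-j}=H\cdot(S_l)_{b-j-n-1}$. The lemma follows because the $q$-th power map is additive.
\end{proof}

Fix Hermitian norms on $H$ and $H'$, and let $\varphi'$ be the Fubini--Study weight of $H'$. For a Hermitian operator $0<\Sigma\leq1$ on $H$, let $\Phi_\Sigma$ be the embedding obtained by applying $\Sigma^{1/2}$ to an orthonormal basis. Put $\varphi_\Sigma=\log|\Phi_\Sigma|^2$.

\begin{lemma}\label{lem:lech}
One has $\langle\varphi_\Sigma+\varphi',\dots,\varphi_\Sigma+\varphi'\rangle\geq C\log\det\Sigma-O_X(1)$.
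\end{lemma}

\begin{proof}
Let $\Res$ be the Chow form of the embedding by $H\otimes H'$. An orthonormal basis $(s_i)$ of $H$ splits it into multihomogeneous components $\Res_\chi$. Give $s_i$ an integer weight $\lambda_i\geq0$, and give $H'$ weight zero. Let $w(q)$ be the least total weight of a monomial basis of $H^0(X,qbA)$. By \cite[Proposition~2.11]{Mumford},
\[
\min\{\chi\cdot\lambda:\Res_\chi\neq0\}=\lim_{q\to\infty}(n+1)!\,w(q)/q^{n+1}.
\]
Lemma~\ref{lem:frobenius} bounds this by $C\sum\lambda_i$. The bound extends to real $\lambda_i\geq0$ by homogeneity and continuity.

Suppose that $\Sigma s_i=e^{-\lambda_i}s_i$. The squared norm of the transformed Chow form is $\sum_\chi e^{-\chi\cdot\lambda}\|\Res_\chi\|^2$. This is at least $(\det\Sigma)^C$ times the least nonzero $\|\Res_\chi\|^2$. The components that are nonzero for one basis remain bounded below for nearby bases. Compactness of the unitary group and \eqref{eq:chow} finish the proof.
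\end{proof}

Let $\Phi:X\to\PP^N$ be an embedding. Put $\cL=\Phi^*\cO(1)$, $\varphi=\log|\Phi|^2$ and $\omega=dd^c\varphi$. Let $e^\psi$ be the sum of the squared Wronskians of $n+1$ coordinates of $\Phi$. Then $\psi$ is a smooth weight on $K_X+(n+1)\cL$, the form $\theta=dd^c\psi$ is semipositive, and $e^{\psi-(n+1)\varphi}$ is a constant multiple of $\omega^n$. Put
\[
\nu=\omega^n+\theta\wedge\omega^{n-1}.
\]
We write $(x,y)$ for the Hermitian product of unit lifts of $\Phi(x)$ and $\Phi(y)$.

\begin{prop}\label{prop:balance}
Fix $m_0$, and let $\Phi_0$ be an embedding with $\Phi_0^*\cO(1)=m_0A$. For a suitable $\Sigma$, the Segre product $\Phi=\Phi_0\otimes\Phi_\Sigma$ satisfies
\begin{equation}\label{eq:balance}
\int_X|(x,y)|^2\,d\nu(y)\leq C\qquad\text{for all }x\in X.
\end{equation}
\end{prop}

\begin{proof}
Put $\mathcal G(\Sigma)=\langle\psi,\varphi,\dots,\varphi\rangle$, and let $\varphi_0,\psi_0$ be the weights of $\Phi_0$. Multiplying $n+1$ sections by a section $s$ multiplies their Wronskian by $s^{n+1}$. Hence $\psi\geq\psi_0+(n+1)\varphi_\Sigma$, and
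\begin{equation}\label{eq:G}
\mathcal G(\Sigma)\geq\langle\psi_0+(n+1)\varphi_\Sigma,\ \varphi_0+\varphi_\Sigma,\dots,\varphi_0+\varphi_\Sigma\rangle .
\end{equation}
Consider weights of the form $a\varphi_\Sigma+\chi$, with $a\geq0$ and $\chi$ a fixed smooth weight on a semiample bundle. Any pairing of such weights is at most $O_X(1)$. Indeed, we may take each $\chi$ semipositive at a cost $O_X(1)$, and then the pairing increases with $\Sigma\leq1$. Each weight on the right of \eqref{eq:G} has this form, and so does its difference from $C(\varphi_\Sigma+\varphi')$ for a bounded integer $C$. Multilinearity and Lemma~\ref{lem:lech} therefore give
\[
\mathcal G(\Sigma)\geq C_1\log\det\Sigma-O_X(1)
\]
with $C_1$ bounded. Thus $\mathcal G-(C_1+1)\log\det$ attains its minimum at some $0<\Sigma\leq1$.

Fix $x$ and vary $\Sigma$ as $\Sigma^{1/2}(1-t\Pi)\Sigma^{1/2}$, $t\geq0$. For a suitable orthogonal projector $\Pi$ of rank one, $\varphi$ decreases at $t=0$ at the rate
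\[
g(y)=\cos^2d_{\Phi_\Sigma}(x,y)\geq|(x,y)|^2 .
\]
Locally, $e^\psi$ is the determinant of the Gram matrix $J$ of $\Phi$ and its first derivatives, and $e^\varphi=J_{00}$. The matrix $J$ decreases at a rate $J'\geq0$, and $\operatorname{tr}(J^{-1}J')\geq J'_{00}/J_{00}$. So $\psi$ decreases at least at the rate $g$, and $\mathcal G$ decreases at least at the rate $\int g\,d\nu$. Since $\log\det$ decreases at the rate $1$, minimality gives $\int g\,d\nu\leq C_1+1$.
\end{proof}

\section{Charts of bounded volume}

In Sections 4 and 5 we fix $\Phi$ as in Proposition~\ref{prop:balance} and $0<\epsilon\leq1/10$. Constants may depend on $m_0$ and $\epsilon$. Note that $d_\Phi\geq d_{\Phi_0}$.

Call a subset $\cN\subset X$ \emph{sparse} if each $d_\Phi$-ball of radius $1/10$ contains boundedly many of its points. By \eqref{eq:lelong} and \eqref{eq:balance}, a set that is $c$-separated for $d_\Phi$ is sparse, and every sparse set satisfies
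\begin{equation}\label{eq:sum}
\sum_{y\in\cN}|(x,y)|^2\leq C\qquad(x\in X).
\end{equation}
A sparse set has at most $CA^n$ points.

\subsection{Reduction of the ambient dimension}
We add peak sections over color classes, as in Donaldson's construction \cite{Don}.

\begin{lemma}\label{lem:color}
There is an embedding $f=(\sigma_0:\dots:\sigma_m)$ by sections of $3\cL$, with $m>n$ bounded, such that $|\sigma|\asymp|\Phi|^3$, $f^*\omega_{\mathrm{FS}}\leq C\omega$, and
\[
d_f(x,x')\geq c_0\quad\text{whenever}\quad\epsilon/2\leq d_\Phi(x,x')\leq\epsilon ,
\]
for a constant $0<c_0\leq1/10$.
\end{lemma}

\begin{proof}
Let $\cN$ be a maximal $(\epsilon/100)$-separated set, and let $\beta>0$ be small. Join $y,y'\in\cN$ if some $x$ satisfies $|(x,y)|\geq\beta$ and $|(x,y')|\geq\beta$. Applying \eqref{eq:sum} to $\cN$ and to a $(\beta/2)$-net shows that this graph has degree bounded in terms of $\beta$. Color it with boundedly many colors, and let $\sigma_i=\sum(\cdot,y)^3$, summed over the points of color $i$.

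At a given $x$, at most one term of $\sigma_i$ has $|(x,y)|\geq\beta$. By \eqref{eq:sum}, the others contribute at most $C\beta$, with $C$ independent of $\beta$. For small $\beta$ this gives $|\sigma|\asymp|\Phi|^3$. The derivative of $\sigma_i$ is also bounded by \eqref{eq:sum}. Given $x,x'$ as in the statement, let $i,i'$ be the colors of the nearest points of $\cN$. Then
\[
|\sigma_i(x)\sigma_{i'}(x')|-|\sigma_i(x')\sigma_{i'}(x)|\geq\cos^6(0.01\epsilon)-\cos^6(0.49\epsilon)-C\beta\geq c .
\]
Appending $2n+2$ very small general sections makes $f$ an embedding.
\end{proof}

Put $d_X=\min(c_0,d_f)$ where $d_\Phi\leq\epsilon$, and $d_X=c_0$ elsewhere. If $d_X<c_0$, then $d_\Phi<\epsilon/2$. It follows that $d_X$ is a metric, and that $f$ maps each open $d_X$-ball of radius $c_0/2$ onto a closed submanifold of a ball in $\PP^m$. By \eqref{eq:lelong} and \eqref{eq:balance}, sets that are $c$-separated for $d_X$ are sparse.

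Use rescaled unitary affine coordinates centered at $f(x_0)$. The $d_X$-ball of radius $c_0/2$ about $x_0$ then becomes a closed submanifold $X_{x_0}$ of the unit ball of $\C^m$. We call it a \emph{chart}, and write $X_{x_0}(t)$ for its intersection with the closed ball of radius $t$. Every chart has bounded volume and bounded $\nu$-mass. Inside a chart, distances are Euclidean and subvarieties of $X$ are replaced by their intersections with the chart.

\subsection{Divisors that detect the curvature}

\begin{prop}\label{prop:divisors}
There are smooth divisors $D_1,\dots,D_k\in|K_X+3(n+2)\cL|$, with $k$ bounded, such that:
\begin{enumerate}[label=(\roman*)]
\item no $n+1$ of them meet, and each has bounded volume in every chart;
\item on $X_{x_0}(1/2)$ the second fundamental form of $X$ satisfies $|\II|\leq C/r$, where $r(y)$ is the minimum of $1/4$ and the $(n+1)$-st smallest of the numbers $\dist(y,D_i)$.
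\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: ramification.} In a chart, take a proper linear projection $\pi:G\to\Delta\subset\C^n$ as in Section~\ref{sec:analytic}, with ramification divisor $R$. The function $g=\pi^*d\mathrm{vol}/\omega^n$ is bounded, and
\[
dd^c\log g=[R]-\theta+(n+1)\omega .
\]
Pair this identity with $\pi^*(\chi\,\omega_\Delta^{n-1})$, where $\omega_\Delta$ is the Euclidean form and $\chi$ is a cutoff equal to one on $\frac12\Delta$. We obtain
\[
\operatorname{vol}\bigl(\pi_*R\cap\tfrac12\Delta\bigr)\leq C\nu(G)+C\int_Gg|\log g|\,\omega^n\leq C .
\]
By \eqref{eq:lelong}, some $w_0\in\frac14\Delta$ lies at distance at least $c$ from $\pi(R)$. Choose a sparse set of centers for which the sets $G\cap\pi^{-1}(\frac18\Delta)$ cover $X$. The union $\cN$ of the corresponding fibers $G\cap\pi^{-1}(w_0)$ is sparse.

\emph{Step 2: sections with few zeros.} Let $\gamma=(\gamma_\alpha)$ be the vector of Wronskians of $f$. Give $K_X+3(n+2)\cL$ the norm $\|s\|=|s|/(|\Phi|^3|\gamma|)$. In a chart, let $\sigma_0$ be the coordinate used as denominator. Then $s/\sigma_0^{n+2}$ is an $n$-form whose Euclidean norm is comparable to $\|s\|$.

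Suppose that $\|s\|\leq C$ everywhere and $\|s\|\geq1/2$ on $\cN$. We claim that $\Div s$ has bounded volume in every chart. Write $s/\sigma_0^{n+2}=h\,\pi^*(dw_1\wedge\dots\wedge dw_n)$, and put $u=\pi_*\log|h|^2$. Then
\[
dd^cu=\pi_*\Div s-\pi_*R,\qquad\int_\Delta u^+\leq C,\qquad u(w_0)\geq-C .
\]
Add to $u$ the Newtonian potential of the trace measure of $\pi_*R$ on $\frac12\Delta$. The sum is subharmonic there and satisfies the same two bounds. So its Riesz mass on $\frac14\Delta$, which is the volume of $\pi_*\Div s$, is bounded. By Section~\ref{sec:analytic}, $\Div s$ is then locally a branched cover of bounded degree of a ball in $\C^{n-1}$. Hence it has bounded volume over $\frac18\Delta$, which proves the claim.

We find such a section by Bang's argument \cite{Bang}. Let $\kappa(x,y)$ be the Hermitian product of unit lifts of $\Phi^{\otimes3}\otimes\gamma$ at $x$ and $y$. Choose complex numbers $\zeta_y$ of modulus one that maximize $\sum_{x,y\in\cN}\bar\zeta_x\kappa(x,y)\zeta_y$, and put $s=\sum_y\zeta_y\kappa(\cdot,y)$. Maximality in $\zeta_x$ gives
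\[
\operatorname{Re}\sum_{y\neq x}\bar\zeta_x\kappa(x,y)\zeta_y\geq0,
\]
so $\|s\|\geq1$ on $\cN$. Also $\|s\|\leq C$, by \eqref{eq:sum}.

For $\xi=(\xi_{i\alpha})$ in a small fixed ball, the claim applies to
\[
s_\xi=s+\sum\xi_{i\alpha}\sigma_i\gamma_\alpha .
\]
Let $e_0$ be a bounded integer, specified in Step 3. Take a finite grid in this ball such that every nonzero polynomial of degree at most $e_0$ is nonzero at $n+1$ of its points. This property persists in a compact neighborhood of the grid. Let $\Xi$ be a general perturbation in that neighborhood, and let the $D_i$ be the divisors of $s_\xi$, $\xi\in\Xi$. Bertini's theorem gives (i).

\emph{Step 3: curvature.} Suppose that $|\II|(x_j)r(x_j)\to\infty$ along a sequence of varieties and charts. At most $n$ of the $D_i$ meet $B(x_j,r(x_j))$. Let $y_j$ maximize the product of $|\II|$ and the distance to the boundary on $X\cap B(x_j,r(x_j)/2)$. Dilate at $y_j$ by $|\II|(y_j)$. The dilated manifolds have $|\II|\leq2$ on balls that exhaust $\C^m$.

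A subsequence of the components through the origin converges smoothly to a connected immersed manifold $Y$ with nonconstant Gauss map. Its image $Y'$ is algebraic of bounded degree, and $Y$ is a finite covering of the normalization of $Y'$. In particular, bounded holomorphic functions on $Y$ are constant.

In the chart we have $s/\sigma_0^{n+2}=\sum g_\alpha\,\gamma_\alpha/\sigma_0^{n+1}$, where the $g_\alpha$ are bounded holomorphic functions by \eqref{eq:sum}. They converge to constants on $Y$. The $\gamma_\alpha/\sigma_0^{n+1}$ are restrictions of polynomial $n$-forms that span $\Omega^n_{\C^m}$ at each point. So after rescaling, $s_\xi$ converges to the restriction of a constant $n$-form $\Omega(\xi)$, and $\xi\mapsto\Omega(\xi)$ is affine and surjective. By Hurwitz's theorem, for all but $n$ points $\xi$ of the limiting grid, $\Omega(\xi)|_Y$ vanishes either nowhere or identically.

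The Gauss image of the regular locus of $Y'$ has positive dimension, so a general hyperplane meets it without containing it. Since $Y'$ lies in a bounded family, the remaining hyperplanes lie in a hypersurface of bounded degree $e_0$. This degree depends only on $m$ and on the volume bound for the charts. We have contradicted the choice of the grid.
\end{proof}

\section{Local equations and magnifications}

\subsection{Local equations}
We need equations whose absolute value does not depend on the chart, up to a bounded factor. Let $S$ be an analytic set of pure dimension $d<m$ and bounded volume in the unit ball. Fix a cutoff $\chi$ equal to one on $B(0,1/4)$ and supported in $B(0,1/2)$. For $y\in B(0,1/8)\setminus S$ put
\[
I_S(y)=\int_S\chi\log|z-y|^2\,\bigl(dd^c\log|z-y|^2\bigr)^d .
\]
More generally, consider $\int_S\chi\,\phi_0\,dd^c\phi_1\wedge\dots\wedge dd^c\phi_d$. Here the $\phi_i$ are smooth and plurisubharmonic near $S$, with bounded $C^2$-norm outside a ball on whose neighborhood $\chi=1$. By Stokes' formula, the measure has bounded mass and the integral is symmetric in the $\phi_i$ up to $O(1)$. This gives the following \emph{comparison principle}: if $\phi_i\leq\phi_i'+O(1)$ on $S$ for all $i$, then the integrals satisfy the same inequality.

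In particular, $I_S(y)$ changes by $O(1)$ under a change of coordinates with bounded distortion. The same holds if $S$ or $\chi$ is changed at distance at least $c$ from $y$.

\begin{lemma}\label{lem:equations}
There are constants $0<c_1<1/8$ and $k_0$, and a holomorphic map $P_S:B(0,c_1)\to\C^l$ with $l$ bounded, such that:
\begin{enumerate}[label=(\roman*)]
\item $P_S$ is bounded, and at each point its Taylor polynomial of degree $k_0$ has norm at least $c$;
\item $P_S$ vanishes on $S$, and $\log|P_S|^2=I_S+O(1)$ off $S$.
\end{enumerate}
If $S$ is tame, then so is $P_S$.
\end{lemma}

\begin{proof}
By compactness of the family of cycles, we may assume that $S$ is close to a fixed cycle $S_\infty$. Choose independent linear forms $\ell_0,\dots,\ell_d$, any $d$ of which have only isolated common zeros on $S_\infty$. Choose a ball $B=B(0,\rho)$, $\rho<1/4$, whose boundary avoids these zeros. For $\ell$ near the chosen tuple and $y$ near $0$, put
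\[
P_i(\ell,y)=\prod_x\ell_i(y-x).
\]
The product is over the points $x\in S\cap B$ with $\ell_j(x)=\ell_j(y)$ for all $j\neq i$, counted with multiplicity.

As a function of $\ell(y)\in\C^{d+1}$, each $P_i$ is an equation of the cycle $\ell_*(S\cap B)$. It is monic in the $i$-th coordinate, with bounded degree and bounded roots. So $\log|P_i|$ is bounded in $L^1$. The pluriharmonic function $\log|P_i/P_0|$ is therefore bounded on a smaller ball.

Let $\mathbb E_i$ denote averaging in $\ell_i$ against a smooth probability measure with small support. Then $\phi_i(z)=\mathbb E_i\log|\ell_i(z-y)|^2$ equals $\log|z-y|^2+O(1)$. It follows that $\log|P_i|\leq\mathbb E_i\log|P_i|+O(1)$. Apply this for $i=0,\dots,d$ in turn, using $|P_i|\asymp|P_0|$. We obtain
\[
\sup_\ell\log|P_0(\ell,y)|^2=\mathbb E_0\cdots\mathbb E_d\log|P_0(\ell,y)|^2+O(1).
\]
By the Poincar\'e--Lelong formula, the average is $\int_{S\cap B}\phi_0\,dd^c\phi_1\wedge\dots\wedge dd^c\phi_d$. By the comparison principle, this is $I_S(y)+O(1)$.

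The supremum may be taken over the support of the measures or over a larger neighborhood. So Cauchy's estimate shows that it is attained up to $O(1)$ on a fixed finite set of tuples $\ell$. Let $P_S$ be the vector of the corresponding functions $P_0(\ell,\cdot)$. Property (i) holds because these are monic of bounded degree. Tameness holds because the products have boundedly many factors.
\end{proof}

\subsection{Magnifications}
Fix a sparse set of centers $x_0$ such that the sets $X_{x_0}(c_1/16)$ cover $X$. From now on we use only these charts. They overlap boundedly, and there are at most $CA^n$ of them.

In a chart, let $S$ run through $X,D_1,\dots,D_k$. For $|y|\leq c_1/2$ and $\lambda\in\C$, let $w_S(y,\lambda)$ be the Taylor polynomial of degree $k_0$ of $u\mapsto P_S(y+\lambda u)$. Put $k_1=(k+1)k_0+1$. Choose one number $\eta>0$ such that $\eta\leq r^{k_1}$ on all the sets $X_{x_0}(1/2)$. Define
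\[
w(y,\lambda)=\Bigl(\eta,\ \bigotimes_Sw_S(y,\lambda),\ \lambda^{k_1}\Bigr)\in\mathbb W=\C\oplus\mathbb W_0\oplus\C .
\]
The space $\mathbb W$ has bounded dimension. The group $\C^*$ acts on it with orthogonal weight spaces of weights $0,\dots,k_1$, and $w(y,t\lambda)=t\cdot w(y,\lambda)$. By Lemma~\ref{lem:equations}(i),
\begin{equation}\label{eq:middle}
\Bigl|\bigotimes_Sw_S(y,\lambda)\Bigr|\geq c|\lambda|^{k_1-1}\qquad(|\lambda|\leq1).
\end{equation}

\begin{lemma}\label{lem:limit}
Suppose that $[w(y_j,\lambda_j)]\to p\in\PP(\mathbb W_0)$ along a sequence of varieties and charts, with $\lambda_j\neq0$ and $|y_j|\leq c_1/3$. Then $\lambda_j\to0$, and $p=[\bigotimes Q_S]$ for polynomial maps $Q_S$. Moreover:
\begin{enumerate}[label=(\roman*)]
\item the sets $(S-y_j)/\lambda_j$ converge locally to $S_\infty=\{Q_S=0\}$ in the Hausdorff sense;
\item if $u_j\to u$ and $t_j\to t\neq0$, then $[w(y_j+\lambda_ju_j,t_j\lambda_j)]\to[\bigotimes Q_S(u+t\,\cdot)]$.
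\end{enumerate}
\end{lemma}

\begin{proof}
The last coordinate of $w$ is negligible compared with the middle one, which is $O(1+|\lambda_j|^{k_1-1})$. Hence $\lambda_j\to0$. The Taylor remainder is $O(|\lambda_j|^{k_0+1})$, whereas $|w_S|\geq c|\lambda_j|^{k_0}$. So suitable scalar multiples of $P_S(y_j+\lambda_ju)$ converge locally uniformly to a polynomial map $Q_S\neq0$. This gives (ii), and shows that $Q_S$ vanishes at all limit points of the dilated sets.

Conversely, suppose that $u$ stays away from the dilated sets along a subsequence. For any fixed $u'$, the ratio $|z-y_j-\lambda_ju'|/|z-y_j-\lambda_ju|$ is bounded on $S$, independently of $j$. By Lemma~\ref{lem:equations}(ii) and the comparison principle, $|Q_S(u')|$ is at most a finite multiple of $|Q_S(u)|$. Thus $Q_S(u)\neq0$.
\end{proof}

For fixed $a$, the map $\lambda\mapsto[w(a,\lambda)]$ is a morphism $\PP^1\to\PP(\mathbb W)$ of degree $k_1$. Let $\Gamma_a$ be its image and let $F(a)=\Res_{w(a,\cdot)}$ be its Chow form. The curve $\Gamma_a$ records the appearance of $X$ and the $D_i$ near $a$ at all scales. The map $F$ is holomorphic and nowhere zero. By compactness of the Chow variety, $\Gamma_a$ depends uniformly continuously on $[F(a)]$.

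\subsection{Global control of the magnifications}
Each chart has its own map $F$. We now dominate all of them by one morphism on each divisor. Put $A_i=(3(n+2)\cL+2A)|_{D_i}$. Since $A_i-K_{D_i}=2(A-K_X)|_{D_i}$, the pair $(D_i,A_i)$ is admissible. Also $A_i^{n-1}\leq CA^n$.

\begin{prop}\label{prop:separate}
Assume $n\geq2$. For each small $\delta>0$ there are $\delta'>0$ and morphisms $\Psi_i$ on $D_i$, defined by sections of a bounded multiple of $A_i$, with the following property. If $d_{\Psi_i}(a,a')\leq\delta'$ and $a\in X_{x_0}(c_1/4)$, then $a'$ lies in the same chart, and
\[
|a-a'|\leq\delta,\qquad\dist([F(a)],[F(a')])\leq\delta .
\]
The multiple and $\delta'$ depend only on $\delta,n,m_0,\epsilon$.
\end{prop}

\begin{proof}
We first compare two charts at a point $a$ that lies in the ball of radius $c_1/2$ of both. By Lemma~\ref{lem:equations}(ii), the two functions $|P_S|$ are comparable on a ball of fixed radius about $a$. For $|\lambda|\leq c$ we have $|w_S(a,\lambda)|\asymp\sup_{B(a,|\lambda|)}|P_S|$, and multiplying $\lambda$ by a constant changes this by a bounded factor. For $|\lambda|\geq c$ we have $|w(a,\lambda)|\asymp|\lambda|^{k_1}$. So the two weights $\log|w(a,\cdot)|^2$ on $\cO_{\PP^1}(k_1)$ differ by $O(1)$. By \eqref{eq:chow} on $\PP^1$, the two values of $|F(a)|$ are comparable.

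We patch these functions as in \cite[\S3]{Dem92}. In each chart take a cutoff $\chi_{x_0}$ equal to one on $B(0,c_1/3)$ and supported in $B(0,c_1/2)$. Put
\[
u=\log\sum_{x_0}\chi_{x_0}^2|F_{x_0}|^2,\qquad p_{x_0}=e^{-u}\chi_{x_0}^2|F_{x_0}|^2 .
\]
The comparison above gives $p_{x_0}\asymp\chi_{x_0}^2$. By convexity,
\[
dd^cu\geq\sum p_{x_0}\,dd^c\log\bigl(\chi_{x_0}^2|F_{x_0}|^2\bigr)\geq\sum p_{x_0}[F_{x_0}]^*\omega_{\mathrm{FS}}-Cf^*\omega_{\mathrm{FS}} .
\]
In each chart let $G=(f,[F])$, and let $\omega_G$ be the pullback of the product Fubini--Study form. We have obtained a smooth weight $\phi$ on a bounded multiple $b_1A_i$ with $dd^c\phi\geq\omega_G$ on every $D_i\cap X_{x_0}(c_1/3)$.

For a large bounded integer $b_2$, give $H^0(D_i,K_{D_i}+b_1b_2A_i)$ the $L^2$-norm with weight $b_2\phi$. This linear system has no base points. Let $\Psi$ be the morphism defined by an orthonormal basis.

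Suppose that $a,a'$ violate the conclusion. Take a cutoff $\chi$ that is a function of $G$, equals one near $G(a)$, and is supported in a ball of radius $c\delta$ about it. Define $\vartheta\leq0$ as a sum of two terms. The first is $(n-1)\log|G-G(a)|^2$, in local coordinates, cut off in the same ball. The second is the analogous function at $a'$ if $a'\in X_{x_0}(0.3c_1)$. Otherwise it is the analogous function of $f$ alone, cut off in a small $d_X$-ball about $a'$.

Then $\chi$ vanishes near $a'$, the function $\vartheta$ is bounded on the support of $d\chi$, and $e^{-\vartheta}$ is not integrable at $a$ or $a'$. For $b_2$ large in terms of $\delta$, we have $dd^c(b_2\phi+\vartheta)\geq dd^c\phi$. For any section $s$, the H\"ormander--Demailly estimate \cite{Dem82} gives a solution of $\bar\partial g=\bar\partial(\chi s)$ with
\[
\int|g|^2e^{-b_2\phi-\vartheta}\leq C\|s\|^2 .
\]
Hence $s'=\chi s-g$ is holomorphic, with $s'(a)=s(a)$, $s'(a')=0$ and $\|s'\|\leq C\|s\|$. Taking for $s$ the reproducing section at $a$ gives $d_\Psi(a,a')\geq1/C$. Let $\Psi_i$ be the Segre product of $\Psi$ with an embedding by $A_i-K_{D_i}$.
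\end{proof}

\section{Existence of small models}

The following statement is the form of the main result that allows induction.

\begin{thm}\label{thm:model}
Fix $n,m_0,e$ and $\epsilon>0$. Let $(X,A)$ be admissible of dimension $n$, and let $\Phi_0:X\to\PP^N$ be a morphism with $\Phi_0^*\cO(1)=m_0A$. There is a measure $\mu$ on $X$, with $\mu(X)\leq CA^n$, that has the following property.

Let $O\subset O^+\subset X$ be compact tame sets such that $O^+$ contains every $x$ with $d_{\Phi_0}(x,O)\leq\epsilon$. Let $\widetilde O^+\to O^+$ be a tame covering of degree at most $e$, and let $\widetilde O$ be its restriction to $O$. Then $\widetilde O\to\widetilde O^+$ has size at most $\mu(O^+)$.
\end{thm}

For $n=0$, take $e$ times the counting measure. Assume $n\geq1$. We may suppose that $\epsilon\leq1/10$ and, after a Segre product, that $\Phi_0$ is an embedding. The constructions of Sections 3--5 then apply.

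In a chart, put $\Omega=X_{x_0}(c_1/4)\times S^1$ and define
\[
\tau(x,\zeta)=\bigl(x,\lambda,[w(x,\lambda)]\bigr)\in\C^m\times\C\times\PP(\mathbb W),\qquad\lambda=r(x)\zeta .
\]
As before, $U(z,t)\subset\Omega$ is the preimage of the closed ball of radius $t$ about $z$.

\begin{lemma}\label{lem:local}
For every $t>0$ there is $0<t'<t/2$, independent of $X$, with the following property. Let $z=\tau(x,\zeta)$ with $x\in X_{x_0}(c_1/8)$. Put $U=U(z,t')$ and $U^+=U(z,t)$. Then one of the following holds.
\begin{enumerate}[label=(\alph*)]
\item The inclusion $U\to U^+$ is tamely homotopic to a map with at most $1/t'$ values.
\item For some $i$ there are compact tame sets $O_1\subset O_1^+\subset D_i\cap X_{x_0}(c_1/4)$ such that $O_1^+$ contains the $t'$-neighborhood of $O_1$ in $D_i$, measured by $a\mapsto(a,[F(a)])$. There are a tame covering $Y\to O_1^+\times S^1$ and a branched cover $E\to U$, both of degree at most $1/t'$. The composite $E\to U\to U^+$ is tamely homotopic to a composite of tame maps
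\[
E\longrightarrow Y|_{O_1\times S^1}\hookrightarrow Y\longrightarrow U^+ .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Otherwise there is a sequence of varieties, charts and points $z_j=\tau(x_j,\zeta_j)$ for which both alternatives fail with $t'=1/j$. We may assume that $z_j\to(x_\infty,\lambda_\infty,p)$. We verify one alternative for large $j$, with degrees bounded independently of $j$. The sets and maps below are defined by first-order formulas of fixed shape and by taking connected components. So they are tame with a fixed exponent. We mostly omit $j$ from the notation.

We use one elementary fact. In a ball whose radius is small compared with the inverse of a bound for $|\II|$ nearby, each component of $X$ is a graph over a convex set and has a unique point nearest to the center. The volume bound and monotonicity show that there are boundedly many components.

Suppose that $\lambda_\infty\neq0$. On a fixed ball about $x_j$, the curvature is bounded by Proposition~\ref{prop:divisors}, and $\tau$ is uniformly Lipschitz by \eqref{eq:middle}. Contract the components of $X$ in a small ball about $x_j$, and contract a small arc about $\zeta_j$. This gives (a).

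Now suppose that $\lambda_\infty=0$. By \eqref{eq:middle} and the choice of $\eta$, we have $p\in\PP(\mathbb W_0)$. Let $X_\infty$ and $D_{i,\infty}$ be the algebraic sets given by Lemma~\ref{lem:limit}. Then $0\in X_\infty$, and the $(n+1)$-st smallest of the distances $\dist(0,D_{i,\infty})$ equals $1$.

\emph{Step 1: passage to the ambient space.} For small $\alpha>0$ put
\[
T=\{(y,\lambda):|y-x_j|\leq\alpha,\ \dist([w(y,\lambda)],p)\leq\alpha\}\subset\C^m\times\C^* .
\]
In this step, $o(1)$ refers to $\alpha\to0$ and $j\to\infty$. By Lemma~\ref{lem:limit}, $r(y)=(1+o(1))|\lambda|$ on $T$. So $(X-y)/\lambda$ has bounded curvature on $B(0,1/2)$, and its sheets converge smoothly to branches of $X_\infty$. Fix a small $\rho>0$ such that every branch meeting $\bar B(0,\rho)$ passes through $0$. Each component of $X\cap\bar B(y,\rho|\lambda|)$ then has a unique point $x'$ nearest to $y$, and $|x'-y|=o(|\lambda|)$.

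The triples $(y,\lambda,x')$ form a covering $\widetilde T\to T$ of bounded degree. By Lemma~\ref{lem:limit}(ii), the map $(y,\lambda,x')\mapsto(x',\lambda/|\lambda|)$ sends $\widetilde T$ into $U^+$ for small $\alpha$ and large $j$. Fix such an $\alpha$. The inclusion $U\to U^+$ factors through $\widetilde T$ by $(x,\zeta)\mapsto(x,r(x)\zeta,x)$. Since homotopies lift to $\widetilde T$, it suffices to prove (b) with $U\to T$ in place of $U\to U^+$.

\emph{Step 2: the branched cover.} Choose $i$ with $D_{i,\infty}\neq\varnothing$. As a limit of cycles, this set has pure dimension $n-1$. Choose a linear map $\ell:\C^m\to\C^{n-1}$ that is finite on it, and a point $a_0\in D_{i,\infty}\cap\ker\ell$. Take a ball $\bar B(a_0,\rho')$ that contains no other point of this intersection. Put
\[
E=\{(x,\zeta,a)\in U\times D_i:\ \ell(a)=\ell(x),\ |a-x-\lambda a_0|\leq\rho'|\lambda|\},
\]
where $\lambda=r(x)\zeta$. By Lemma~\ref{lem:limit}(i), $(a-x)/\lambda\to a_0$ uniformly on $E$ as $j\to\infty$. With the intersection multiplicities, $E\to U$ is therefore a branched cover for large $j$. Its degree is bounded independently of $j$, because the dilated cycles have locally bounded volume.

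By Lemma~\ref{lem:limit}(ii), $[w(a,\lambda)]$ converges uniformly on $E$ to
\[
p'=\Bigl[\bigotimes Q_S(a_0+\cdot)\Bigr].
\]
Let $O_1$ be the image of $E$ in $D_i$. For a small fixed $\alpha'>0$ put
\[
O_1^+=\{a\in D_i:|a-x_j|\leq\alpha',\ \dist(p',\Gamma_a)\leq\alpha'\}.
\]
For large $j$ this contains the required neighborhood of $O_1$, since $\Gamma_a$ depends uniformly continuously on $[F(a)]$. The point $p'$ has no component of weight $k_1$. It has none of weight $0$ either, because $Q_X(a_0)=0$. So for each $a\in O_1^+$ there is $\lambda\in\C^*$ with $[w(a,\lambda)]$ within $\alpha'$ of $p'$.

\emph{Step 3: choice of the scale.} We construct a set $Y_0\subset O_1^+\times\C^*$. For each point of $E$ we also construct a path $(a,\lambda_s)$ from $(a,\lambda)$ to $Y_0$, depending continuously on that point. On $Y_0$ and along these paths, $[w]$ will stay within a fixed multiple of $\alpha'$ of $p'$.

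Suppose first that $p'$ is not fixed by $\C^*$. Choose a ratio $h$ of two linear forms of different weights, with $h(p')=1$. Then $h(w(a,\lambda))$ is a monomial in $\lambda$ of degree $q\neq0$. For $a\in O_1^+$, the equation $h(w(a,\lambda))=1$ has $|q|$ solutions. Their images $[w(a,\lambda)]$ are close to the translates of $p'$ by the $|q|$-th roots of unity. For small $\alpha'$, the solutions whose images are close to $p'$ itself form a covering $Y_0$ of $O_1^+$. Let $\lambda_s$ be the segment from $\lambda$ to $\lambda\,h(w(a,\lambda))^{-1/q}$, using the root near $1$.

Suppose next that $p'$ is fixed, of weight $q$. Then $0<q<k_1$. Write $w(a,\lambda)=\sum_l\lambda^lw_l(a)$ by weights. On $O_1^+$, the point $[w_q(a)]$ is close to $p'$. The function
\[
\varrho\longmapsto\sum_{l\neq q}\varrho^{2(l-q)}\,|w_l(a)|^2/|w_q(a)|^2
\]
is strictly convex and proper in $\log\varrho$, because $w_0(a)$ and $w_{k_1}(a)$ are nonzero. So it has a unique minimizer $\varrho(a)$, which is continuous in $a$. Put
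\[
Y_0=\{(a,\lambda):|\lambda|=\varrho(a)\}\cong O_1^+\times S^1,
\]
and move $\lambda$ radially to this circle. The displayed function decreases along the path, so $[w]$ stays close to $p'$.

In both cases take $\alpha'$ small and $j$ large. By Lemma~\ref{lem:limit}, the map $(a,\lambda)\mapsto(a-\lambda a_0,\lambda)$ sends $Y_0$ and the paths into $T$. Deform $E\to T$ by moving $x$ linearly to $a-\lambda a_0$, and then following $(a-\lambda_sa_0,\lambda_s)$. This homotopy stays in $T$ and ends in a map that factors through $Y_0|_{O_1}\subset Y_0$. In the first case we multiply $Y_0$ by a circle on which the map to $T$ is constant. This proves (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:model}]
Choose a constant $\delta_0>0$ such that every $d_X$-ball of radius $4^{2n+1}\delta_0$ lies in some $X_{x_0}(c_1/8)$. Choose $t_{2n+2}$ much smaller than $\delta_0$. For $j=2n+1,\dots,0$, let $t_j$ be the number $t'$ that Lemma~\ref{lem:local} gives for $t=t_{j+1}/2$.

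Apply Proposition~\ref{prop:separate} with $\delta=t_0$. Then apply the induction hypothesis to $(D_i,A_i)$, with the morphism $\Psi_i$, the radius $\delta'$ and the degree $e'=\lceil e/t_0\rceil$. (For $n=1$ use the counting measure as above.) We obtain measures $\mu_i$ on $D_i$ of mass at most $CA^n$. Put
\[
N(x_0)=1+\sum_i\mu_i(D_i\cap X_{x_0}).
\]
Since the charts overlap boundedly, $\sum_{x_0}N(x_0)\leq CA^n$.

Let $O$, $O^+$ and $\widetilde O^+$ be given. Every chart that meets $O$ lies in $O^+$. In such a chart, we mark the pullback of the covering with a tilde. We claim that
\[
\widetilde U(z,t_j)\longrightarrow\widetilde U(z,t_{j+1}/2)
\]
has size at most $CN(x_0)$, for $z$ as in Lemma~\ref{lem:local}. The homotopies of that lemma lift to the covering, which settles case (a).

In case (b), $\widetilde Y$ is a covering of $O_1^+\times S^1$ of degree at most $e'$. Its pullback under the $e'!$-fold covering of the circle is $Y_1\times S^1$, where $Y_1$ is the restriction of $\widetilde Y$ to $O_1^+\times\{1\}$. By Proposition~\ref{prop:separate}, $O_1^+$ contains the $\delta'$-neighborhood of $O_1$ for $d_{\Psi_i}$. By induction, $Y_1|_{O_1}\times S^1\to Y_1\times S^1$ has size at most $2\mu_i(O_1^+)$. Apply Lemma~\ref{lem:transfer} first to the covering of the circle and then to $\widetilde E\to\widetilde U$. This proves the claim.

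Now let $B$ be a closed $d_X$-ball centered in $O$, of radius $4^l\delta_0$ with $0\leq l\leq2n$. Choose $x_0$ such that the concentric ball of radius $4^{2n+1}\delta_0$ lies in $X_{x_0}(c_1/8)$. Apply Lemma~\ref{lem:glue} to $\tau$ on $\widetilde\Omega$ and the subset $\widetilde B\times\{1\}$. A net with boundedly many points suffices, because $\tau$ takes values in a bounded set of bounded dimension. After forgetting the circle, we find that the inclusion of $\widetilde B$ in the lift of the doubled ball has size at most $CN(x_0)$.

Finally, apply Lemma~\ref{lem:glue} to the map $\widetilde O^+\to(X,d_X)$, with radii $4^l\delta_0$ and a maximal $\delta_0$-separated subset of the image of $\widetilde O$. Each chart contains boundedly many of these points. So $\widetilde O\to\widetilde O^+$ has size at most $C\sum_{x_0\in O^+}N(x_0)$. Take for $\mu$ the measure with mass $CN(x_0)$ at each center $x_0$.
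\end{proof}

\section{Bounds for the torsion}

The torsion subgroups of $H_*$ and $H^*$ have the same order, so we work with homology.

\begin{lemma}\label{lem:hadamard}
Let $g:U\to W$ have size at most $Cv$ and be injective on integral homology. Suppose that $\dim H_*(U,\mathbb F_p)\leq Cv$ for all primes $p$. Then $\#H_*(U,\Z)_{\tor}\leq v^{C'v}$ for a bounded $C'$.
\end{lemma}

\begin{proof}
Let $Mg$ factor up to homotopy through a tame complex $Q$ of rank at most $Cv$. The torsion of the cokernel of an integer matrix has order dividing each nonzero minor of maximal size. So Hadamard's inequality gives $\#H_*(Q)_{\tor}\leq v^{C''v}$. The kernel of $H_*(U,\Z)_{\tor}\to H_*(Q)_{\tor}$ is killed by $M$ and is generated by at most $Cv$ elements. It therefore has order at most $M^{Cv}$.
\end{proof}

\begin{lemma}\label{lem:betti}
If $(X,A)$ is admissible, its total Betti number $b(X)$ over any field is at most $CA^n$.
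\end{lemma}

\begin{proof}
Take a Lefschetz pencil in $|A|$, with smooth member $Y$ and $s$ singular members. Then $b(X)\leq2b(Y)+s$; see \cite{Lamotke}. The number $s$ is the top Chern number of the jet bundle $J^1A$. This bundle is globally generated, so \cite[Corollary~2.6]{DPS} gives
\[
s\leq(K_X+(n+1)A)^n\leq(n+2)^nA^n .
\]
The pair $(Y,2A|_Y)$ is admissible, and we conclude by induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \cite{Dem96}, there is an integer $a=a(n)$ such that $L'=a(K_X+(n+2)L)$ is very ample. Put $A=K_X+(n+2)L'$. Then $(X,A)$ is admissible and $A^n\leq((n+2)a+1)^nV$. Take $v=\max(2,A^n)$, and apply Theorem~\ref{thm:model} with $O=O^+=X$. The identity of $X$ has size at most $Cv$. Lemmas~\ref{lem:hadamard} and \ref{lem:betti} give the result.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:canonical}]
For the upper bound take $L=K_X$. For the lower bound we use classical surfaces isogenous to a product. Let $B$ be a hyperelliptic curve of genus $g\geq2$, and let $B'$ be a curve of genus $3$ with a free involution. Let $S$ be the quotient of $B\times B'$ by the product of the two involutions. Then $K_S$ is ample and $K_S^2=8(g-1)$.

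The surface $S$ is a bundle with fiber $B$ over a curve of genus $2$. It has a section, and its monodromy on $H_1(B,\Z)$ is $\{\pm1\}$. Hence $H_1(S,\Z)=\Z^4\oplus(\Z/2)^{2g}$, and both $H^2(S,\Z)$ and $H^3(S,\Z)$ contain $(\Z/2)^{2g}$. Multiply $S$ by $n-2$ curves of genus $2$ and apply the K\"unneth formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sets}]
We may assume that $Z$ is a proper subset, cut out by $r+1$ nonzero forms $h=(h_0,\dots,h_r)$ of degree exactly $d$. The pair $(\PP^r,\cO(d))$ is admissible. Take $v=\max(2,d^r)$, and put $g(x)=|h(x)|/|x|^d$. For small $\beta>0$, the inclusions
\[
Z\subset O=\{g\leq\beta\}\subset O^+=\{g\leq2\beta\}
\]
are homotopy equivalences, by semialgebraic triviality. Let $\Phi_0=(h:\beta x^{\otimes d})$. The function $\arctan(g/\beta)$ is the distance from $\Phi_0(x)$ to a linear subspace, so it is $1$-Lipschitz for $d_{\Phi_0}$. Theorem~\ref{thm:model} applies with $\epsilon=1/10$, and its constants do not depend on $\beta$. Thus $O\to O^+$ has size at most $Cv$.

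By \cite[Theorem~1]{DP}, the complement of a hypersurface of degree $d'$ in $\PP^r$ is obtained up to homotopy from its general hyperplane section by attaching at most $(d'-1)^r$ cells. Apply this to the intersections of the open sets $\{h_j\neq0\}$. The Mayer--Vietoris sequence and duality give $\dim H_*(Z,\mathbb F_p)\leq C(r)d^r$ for all $p$. Now apply Lemma~\ref{lem:hadamard}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:HL}]
Put $A=K_X+(n+2)L$ and $v=\max(2,V)$. Let $\tau:X\to\PP^{2n+1}$ be an embedding by sections of $L$. Let $\Phi_0$ be its Segre product with a morphism defined by the globally generated bundle $K_X+(n+1)L$.

The unit sphere bundle $W$ of $L^{\oplus j}$ is tame, and it is tamely trivial over the preimages of small balls in $\PP^{2n+1}$. By Theorem~\ref{thm:model}, the hypothesis of Lemma~\ref{lem:glue} holds for $W\to\PP^{2n+1}$, with fixed small radii and $N_z=2\mu(X)$. The net has boundedly many points, so the identity of $W$ has size at most $Cv$.

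The total Betti number of $W$ is at most twice that of $X$. So Lemma~\ref{lem:hadamard} bounds the torsion of $H^*(W,\Z)$. By the Gysin sequence, the cokernel of $c_1(L)^j$ embeds in $H^{n+j}(W,\Z)$. It is finite by the hard Lefschetz theorem, and the result follows.
\end{proof}

\end{document}
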